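\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\tA}{\widetilde A}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}

\title{The distribution of the number of points on $n$-gonal curves over $\F_q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n$, we find the large genus distribution of the number of rational points on a random degree $n$ cover of $\PP^1$, or of any fixed curve, over a finite field $\F_q$ of characteristic $>n$ with $q>4n^8$. For covers with monodromy $S_n$ the fibers become independent, and their mean size is the one conjectured by Wood. With no condition on the monodromy, the limit is an explicit mixture of such distributions, indexed by intermediate curves. In both cases the convergence is exponentially fast.
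\end{abstract}

\section{Introduction}
How many rational points does a random curve of large genus over a fixed finite field have? Wood \cite{Wood} answered this for curves with a degree $3$ map to $\PP^1$. The count is a sum of $q+1$ independent contributions, one from each fiber, and its mean is $q+2-\frac1{q^2+q+1}$. She also conjectured the mean size of a fiber for covers of any degree $n$ with full monodromy, and Bhargava, Shankar and Wang \cite{BSW} proved this for $n\le5$. In this paper we determine the whole distribution in every degree, once $q$ exceeds an explicit polynomial in $n$.

Curves are smooth, projective and geometrically integral. For a curve $E$ over $\F_q$, let $T_{E,n,g}$ be the set of isomorphism classes of degree $n$ maps $\pi:C\to E$ with $C$ of genus $g$. Let $T^{\rm full}_{E,n,g}$ be the subset with geometric monodromy group $S_n$. Covers are always counted with weight $1/|\Aut(C/E)|$, which is constant on $T^{\rm full}_{E,n,g}$. Throughout we assume
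\begin{equation}\label{E:hyp}
n\ge2,\qquad \operatorname{char}\F_q>n,\qquad q>4n^8,
\end{equation}
and we put $\theta=\theta_n=(4n^8/q)^{1/6}<1$. For example, \eqref{E:hyp} holds for $q=p^e$ whenever $p>n\ge2$ and $e\ge9$.

For a partition $\lambda$ of $n$, let $\ind\lambda$ be $n$ minus the number of parts, and let $f_n(x)=\sum_\lambda x^{\ind\lambda}$. Define a random variable $X^{(n)}$ as follows. Choose $\lambda$ with probability $q^{-\ind\lambda}/f_n(q^{-1})$. For each $j$, independently permute the parts equal to $j$ uniformly at random. Then $X^{(n)}$ is the total number of parts left fixed. For $n=3$ this is the variable found in \cite{Wood}. We write $X^{(n)}_1,X^{(n)}_2,\dots$ for independent copies.

\begin{theorem}\label{T:Main}
Assume \eqref{E:hyp}. For $C$ random in $T^{\rm full}_{\PP^1,n,g}$ and $g\to\infty$,
$$\Prob\big(\#C(\F_q)=k\big)=\Prob\big(X^{(n)}_1+\dots+X^{(n)}_{q+1}=k\big)+O_{n,q}(\theta^{2g}).$$
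\end{theorem}

This follows from a statement about individual fibers, which holds over any base.

\begin{theorem}\label{T:ByPoint}
Assume \eqref{E:hyp}, and let $E$ be a curve over $\F_q$. For any integers $(k_z)_{z\in E(\F_q)}$ and for $(C,\pi)$ random in $T^{\rm full}_{E,n,g}$,
$$\Prob\big(\#\pi^{-1}(z)(\F_q)=k_z\text{ for all }z\big)=\prod_{z\in E(\F_q)}\Prob\big(X^{(n)}=k_z\big)+O_{n,E}(\theta^{2g}).$$
\end{theorem}

A random permutation has one fixed point on average, so we obtain the following.

\begin{corollary}
Wood's conjecture \cite[\S3]{Wood} holds for every $n$ and $E$ when $q>4n^8$. That is, the mean number of points in the fiber over $z\in E(\F_q)$ tends to
$$\frac1{f_n(q^{-1})}\sum_\lambda q^{-\ind\lambda}\,\#\{\text{distinct part sizes of }\lambda\}.$$
\end{corollary}

Wood's theorem on trigonal curves has no monodromy condition, and we can remove ours too. For a curve $E$ of genus $h$, put
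$$\kappa_n(E)=\frac{q^{1-h}\,\#\Pic^0(E)(\F_q)}{q-1}\prod_{v}(1-|v|^{-1})f_n(|v|^{-1}),$$
where $v$ runs over closed points and $|v|=q^{\deg v}$. Write $N(C/E)$ for the degree of the discriminant of a cover. Let $\mathcal E$ be the set of isomorphism classes of covers $E'\to E$ of degree $n/a$ for some integer $a=a(E')\ge2$, including $E'=E$. Put
$$w(E')=\frac{\kappa_a(E')\,q^{-aN(E'/E)}}{|\Aut(E'/E)|}.$$

\begin{theorem}\label{T:All}
Assume \eqref{E:hyp}. Then $w=\sum_{E'\in\mathcal E}w(E')$ is finite, and for $C$ random in $T_{E,n,g}$,
$$\Prob\big(\#C(\F_q)=k\big)=\sum_{E'\in\mathcal E}\frac{w(E')}{w}\Prob\Big(X^{(a)}_1+\dots+X^{(a)}_{\#E'(\F_q)}=k\Big)+O_{n,E}(\theta^{2g}).$$
\end{theorem}

For prime $n$ only $E'=E$ occurs. For $n=4$ the other terms describe the covers with monodromy $D_4$, whose distribution was asked for in \cite[\S3]{Wood}.

Our method is to count points on Hurwitz spaces, treating the places with prescribed behavior as punctures. There are $q+1$ such places in Theorem~\ref{T:Main}, and infinitely many base curves in Theorem~\ref{T:All}, so we need estimates that are uniform in the surface. The main input is Theorem~\ref{T:Top}, a bound for the unstable Betti numbers in each degree whose growth rate is independent of the surface and polynomial in $n$. We do not settle Wood's conjecture when $n\ge6$ and $q\le4n^8$.

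\subsection{Related Work}
The limits in Theorem~\ref{T:ByPoint} are those predicted by Bhargava's heuristics \cite{Bha}. For $n\le5$ they are known for all $q$ by \cite{BSW}. For $n=3$ and $E=\PP^1$ there are sharper counts, with a secondary term, due to Kural \cite{Kur} and Ahlquist \cite{Ah1,Ah2}.

For general $n$, the closest work is that of Landesman and Levy \cite{LL1,LL2} and Santens \cite{San}, following the program of Ellenberg, Venkatesh and Westerland \cite{EVW}. Landesman and Levy count $S_n$-extensions of $\F_q(t)$ for $q$ sufficiently large in terms of $n$. They also prove homological stability for covers of punctured surfaces, and compute the stable homology. Santens, again for sufficiently large $q$, allows a local condition at one place of $\F_q(t)$, which controls a single fiber. He leaves open the cases of several places and of other base curves. Ma \cite{Ma} obtains explicit stability slopes over $\F_q[t]$, with $1/3$ as the conjectural slope for simple branching.

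We use the cell decomposition and shuffle algebra of Ellenberg, Tran and Westerland \cite{ETW}; versions for other surfaces appear in \cite{Hoa,BS}. The idea of dividing by several stabilization operators and then restoring them one at a time is from \cite{LL1}. Proposition~\ref{P:Stable} is a qualitative statement of the kind proved in \cite{LL2}, which we derive from the case of a disc in the form we need. Its proof uses an averaging argument of Etingof and Gra\~na \cite{EG}. It also uses configuration spaces of inserted branch points, which Wen \cite{Wen} employs for a related purpose.

\section{Proofs of Theorems \ref{T:Main}, \ref{T:ByPoint} and \ref{T:All}}\label{S:Count}
Let $c\subset S_n$ be the set of transpositions, and let $r=|c|=\binom n2$. Homology has rational coefficients.

\subsection{The topological input}
Let $\Sigma$ be a compact connected oriented surface with a chosen boundary circle $\partial_0$, and let $\rho=1-\chi(\Sigma)$. Let $\Theta$ be a degree $n$ covering space of $\partial\Sigma$, and let $\sgn\Theta$ be the product of the signs of its monodromies. Let $\Conf_m$ be the space of $m$-element subsets of the interior of $\Sigma$. Let $\Hur_m\to\Conf_m$ be the finite covering that parametrizes degree $n$ covers of $\Sigma$ with monodromy $S_n$, simply branched at the $m$ points, together with an isomorphism to $\Theta$ over $\partial\Sigma$.

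The space $\Hur_m$ is empty unless $(-1)^m=\sgn\Theta$. It is nonempty if this holds and $m\ge3n$. Indeed, give $2n-2$ of the points the monodromies $(12),(12),\dots,(1n),(1n)$, and use the others to obtain the required product.

Let $\Gamma$ be a group of automorphisms of $\Theta$ that are trivial over $\partial_0$. It acts freely on $\Hur_m$. Put
$$\widetilde H_i(m)=\ker\big(H_i(\Hur_m/\Gamma)\to H_i(\Conf_m)\big).$$

\begin{theorem}\label{T:Top}
Let $t>1$ and $y>0$ satisfy $2n^4yt^3\le1$. Then
$$\sum_{m,i}\dim\widetilde H_i(m)\,y^it^m\ll\frac{(2\cdot n!)^{\rho}}{|\Gamma|},$$
where the implied constant depends only on $n$, $y$ and $t$.
\end{theorem}

We prove this in Sections~\ref{S:Stable}--\ref{S:Top}. In the rest of this section, implied constants depend only on $n$ and $q$ unless otherwise indicated.

\subsection{Preliminaries}
We first recall the local computation of \cite[\S3]{Wood}. Let $k_v$ be the completion of $\F_q(E)$ at $v$. A degree $n$ \'etale $k_v$-algebra $L$ is tame. It corresponds to a conjugacy class of pairs $\phi,\iota\in S_n$ with $\phi\iota\phi^{-1}=\iota^{|v|}$, and $\Aut L$ is the centralizer of the pair. The \emph{type} of $L$ is the cycle type $\lambda$ of $\iota$, and its discriminant has valuation $\ind L:=\ind\lambda$.

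Given $\iota$, the element $\phi$ runs over a coset of the centralizer of $\iota$. So the algebras of each type have $\sum1/|\Aut L|=1$, and
$$\mu_v(L)=\frac{|v|^{-\ind L}}{|\Aut L|\,f_n(|v|^{-1})}$$
is a probability measure. Under $\mu_v$, the element $\phi$ permutes the cycles of $\iota$ of each length uniformly and independently. If $\deg v=1$, the rational points of the fiber are the cycles fixed by $\phi$, so their number has the law of $X^{(n)}$.

A \emph{branch datum} is a finite set $T$ of closed points of $E$ with a partition $\lambda_v$ of positive index at each. Its degree is $\sum_{v\in T}\deg v\cdot\ind\lambda_v$. Write $|\lambda|$ for the size of the conjugacy class $\lambda$. We have $\sum_{\ind\lambda=k}|\lambda|\le r^k$. Hence, summing over the branch data in which every index is at least $k_0$,
\begin{equation}\label{E:data}
\sum_{(T,\lambda)}\ \prod_{v\in T}\big(2|\lambda_v|u^{\ind\lambda_v}\big)^{\deg v}\le Z_E\Big(\frac{2(ru)^{k_0}}{1-ru}\Big),
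\end{equation}
provided the argument of the zeta function $Z_E$ lies in $(0,1/q)$. Away from the poles, Weil's theorem gives $|Z_E(u)|\ll(1+\sqrt q|u|)^{2h}$. Take $k_0=2$ and $u=1/(q\theta)$. Since $r<q^{1/4}/2$ and $q\theta>q^{5/6}$, the argument is at most $q^{-7/6}$, and the right side of \eqref{E:data} is $O(2^h)$.

The standard generators of the tame fundamental group show that at most $(n!)^{2h}\prod|\lambda_v|^{\deg v}$ geometric covers have a given branch datum. The $\F_q$-forms of each have total weight at most $1$. Applying \eqref{E:data} as above, and then with $k_0=1$ and $u=1/(2n^2q)$, we find:
\begin{enumerate}
\item[(A)] The degree $n$ covers with $N(C/E)=N$ and no simple branch point have total weight $O_E((q\theta)^N)$.
\item[(B)] The covers of degree at most $n$ with $N(E'/E)=j$ have total weight $O_E((2n^2q)^j)$.
\end{enumerate}
By (A) and the next theorem, it makes no difference whether full monodromy refers to the geometric or the arithmetic monodromy group.

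\subsection{Counting covers with local conditions}
\begin{theorem}\label{T:Count}
Assume \eqref{E:hyp}. Let $E$ have genus $h$, let $S$ be a nonempty set of closed points of total degree $s$, and let $L_v$ be a degree $n$ \'etale $k_v$-algebra for each $v\in S$. For every even integer $N$, the weighted number of degree $n$ covers of $E$ with full monodromy, with $N(C/E)=N$, and with completion $L_v$ at each $v\in S$, is
$$\kappa_n(E)\,q^N\prod_{v\in S}\mu_v(L_v)+O\big((4\cdot n!)^{2h+s}(q\theta)^N\big).$$
Moreover $0<\kappa_n(E)\ll2^h$.
\end{theorem}

\begin{proof}
Put $N'=N-\sum_{v\in S}\deg v\cdot\ind L_v$. Fix a branch datum $(T,\lambda)$ disjoint from $S$, with all indices at least $2$ and of degree $N'-m$ for some $m\ge0$. Let $U=E-S-T$. Consider the covers with full monodromy that have type $\lambda_v$ at each $v\in T$ and exactly $m$ geometric branch points in $U$, all simple, together with an isomorphism to $L_v$ at each $v\in S$. These objects have no automorphisms, since $S$ is nonempty. They are parametrized by a finite \'etale scheme $\mathcal H$ over $\Conf_m(U)$.

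Since $n!$ is invertible, this construction works over the Witt vectors of $\F_q$ after lifting $E$, $S$ and $T$; see \cite[Exp.~XIII]{SGA} and \cite[\S3]{ACV}. (The isomorphisms at $S$ can be viewed as isomorphisms over the residual gerbes of a root stack, so they are finite \'etale data.) Over $\mathbb C$ the lifted scheme is homotopy equivalent to $\Hur_m/\Gamma$. Here $\Sigma$ has genus $h$ and one boundary circle for each geometric point of $S\cup T$, the circle $\partial_0$ lies over $S$, and $\Gamma$ is the full automorphism group of $\Theta$ over the circles coming from $T$. Thus
$$\frac{(2\cdot n!)^\rho}{|\Gamma|}\le(2\cdot n!)^{2h+s}\prod_{v\in T}(2|\lambda_v|)^{\deg v}.$$
Also $(-1)^m=\sgn\Theta$, because $N$ is even.

Suppose $\mathcal H$ is nonempty. The direct image of $\Q_\ell$ on $\Conf_m(U)$ is $\Q_\ell\oplus\mathcal L$, with $\mathcal L$ lisse of weight $0$. Its compactly supported cohomology has the same dimensions on the geometric special and generic fibers, as in \cite[\S7]{EVW}. To see this, pass to ordered configurations and forget the points one at a time. Each forgetful map is the complement of a finite \'etale divisor in a smooth proper curve, over a normal base of generic characteristic $0$. So its higher direct images with compact support preserve lisse sheaves \cite[4.7.1]{Katz}. Then take invariants under reordering.

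By Poincar\'e duality, $\dim H_c^{2m-i}(\mathcal L)=\dim\widetilde H_i(m)$. By \cite{Del}, the Frobenius eigenvalues on this group have absolute value at most $q^{m-i/2}$. The trace formula and Theorem~\ref{T:Top}, with $y=q^{-1/2}$ and $t=1/\theta$, give
$$\#\mathcal H(\F_q)-\#\Conf_m(U)(\F_q)\ll(q\theta)^m(2\cdot n!)^{2h+s}\prod_{v\in T}(2|\lambda_v|)^{\deg v}.$$
This also holds if $\mathcal H$ is empty, since then $m<3n$ and $\#\Conf_m(U)(\F_q)\le q^{2m}Z_E(q^{-2})\ll2^h$.

Now sum over $(T,\lambda)$. By \eqref{E:data}, the errors total $O((4\cdot n!)^{2h+s}(q\theta)^{N'})$. The main terms count all branch data of degree $N'$ away from $S$. Their sum is the coefficient of $u^{N'}$ in
$$\prod_{v\notin S}f_n(u^{\deg v})=Z_E(u)\prod_{v\in S}(1-u^{\deg v})\prod_{v\notin S}(1-u^{\deg v})f_n(u^{\deg v}).$$
For $|x|\le q^{-5/6}$ we have $|(1-x)f_n(x)-1|\le4|x|^2$. So on $|u|\le q^{-5/6}$ the last product is holomorphic and bounded by $Z_E(q^{-5/3})^4$. The only pole is at $u=1/q$, and the whole expression is $O(2^{h+s})$ on the boundary circle. By Cauchy's formula the coefficient is
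$$\kappa_n(E)\,q^{N'}\prod_{v\in S}f_n(|v|^{-1})^{-1}+O(2^{h+s}q^{5N'/6}),$$
even when $N'<0$. The same bounds give $\kappa_n(E)\ll2^h$. Dividing by $\prod_{v\in S}|\Aut L_v|$ forgets the isomorphisms at $S$ and proves the theorem.
\end{proof}

Fix a nonempty finite $S$ containing $E(\F_q)$. By Riemann--Hurwitz, $N=2g-2-n(2h-2)$. Summing Theorem~\ref{T:Count} over the relevant $(L_v)$ and dividing by the total proves Theorem~\ref{T:ByPoint}, and hence Theorem~\ref{T:Main}.

\begin{proof}[Proof of Theorem~\ref{T:All}]
Call a factorization $C\to E'\to E$ \emph{admissible} if $C\to E'$ has degree $a\ge2$ and full monodromy. We claim that a cover with a simple branch point has exactly one admissible factorization.

Join two sheets when their transposition lies in the geometric monodromy group. The components of this graph form a system of blocks, preserved by the arithmetic monodromy group, and the corresponding factorization is admissible. Conversely, a transposition preserves each block of any block system whose blocks have size at least $2$. So our blocks refine those of any admissible factorization. The two systems coincide because $S_a$ is primitive.

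Every cover has $O(1)$ factorizations. By (A), we may therefore count admissible factorizations instead of covers, with error $O_E((q\theta)^N)$.

Fix $E'\in\mathcal E$, and put $j=N(E'/E)$. Then $N(C/E')=N-aj$ is even, and $E'$ has genus $j/2+O_E(1)$. Apply Theorem~\ref{T:Count} in degree $a$ to $E'$ and the preimage of $S$, which has degree $O_E(1)$ and contains $E'(\F_q)$. The factorizations through $E'$ with $\#C(\F_q)=k$ have total weight
$$w(E')\,q^N\Prob\Big(X^{(a)}_1+\dots+X^{(a)}_{\#E'(\F_q)}=k\Big)+O_E\Big(\frac{(4\cdot a!)^j(q\theta_a)^{N-aj}}{|\Aut(E'/E)|}\Big).$$
We have $\theta_a\le\theta$ and $(q\theta_a)^a\ge a!\,q^{5/3}$. By (B), the errors sum to
$$O_E\Big((q\theta)^N\sum_{j\ge0}(8n^2q^{-2/3})^j\Big)=O_E((q\theta)^N).$$
Likewise $w\ll_E\sum_j(4n^2/q)^j<\infty$. Dividing by the sum over all $k$ finishes the proof.
\end{proof}

\section{The Stable Homology}\label{S:Stable}
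Define $\Hur_m^{\rm all}$ like $\Hur_m$, but with no condition on the monodromy group. Number the sheets of $\Theta$ at a point $*\in\partial_0$. For $\tau\in c$, let $U_\tau$ be the map that adds two branch points, both with monodromy $\tau$, in a collar near $*$. The $U_\tau$ commute on homology, and their product $U$ maps $\Hur^{\rm all}_m$ into $\Hur_{m+2r}$.

\begin{proposition}\label{P:Stable}
Let $\sigma,\tau\in c$.
\begin{enumerate}
\item[(a)] Every class in $H_i(\Hur_m)$ is killed by a power of $U_\tau-U_\sigma$.
\item[(b)] The projection induces an isomorphism $\varinjlim_{U_\sigma}H_i(\Hur_m)\to\varinjlim H_i(\Conf_m)$, where $m$ runs over the integers with $(-1)^m=\sgn\Theta$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (a)]
Let $Y\to\Hur_m$ be the bundle whose fiber $Y_b$ consists of an interior point of $\Sigma$ that is not a branch point, together with a transposition of the sheets over it. The fiber is connected because the monodromy group is $S_n$. Let $Y^{[k]}\to\Hur_m$ be the bundle of ordered $k$-tuples of such data with distinct underlying points.

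We claim that for fixed $i$ and large $k$, the group $H^i(Y^{[k]})$ is spanned by classes pulled back along the maps that forget one point. This follows if $k\mapsto H^i(Y^{[k]})$ is a finitely generated FI-module. That property passes to subquotients and extensions \cite[Theorem~1.3]{CEF}.

Totaro's description \cite{Tot} of the Leray spectral sequence of $Y_b^{[k]}\subset Y_b^k$ is local, so it applies here. The term $E_2^{a,a'}$ is a sum over set partitions of $\{1,\dots,k\}$ with $k-a'$ blocks. Each summand is $H^a$ of the corresponding diagonal, tensored with a finite-dimensional space attached to the non-singleton blocks. Each singleton block contributes a factor $Y_b$ to the diagonal, and $H^0(Y_b)=\Q$. So $E_2^{a,a'}$ is generated by classes involving at most $a+2a'$ points. This proves finite generation for the fibers. The Serre spectral sequence then proves the claim, because $\Hur_m$ has the homotopy type of a finite complex.

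Choose a nowhere vanishing vector field on $\Sigma$. Replace each of the $k$ marked points by two nearby branch points, placed along the vector field, whose monodromy is the given transposition. This defines $\psi:Y^{[k]}\to\Hur_{m+2k}$.

Up to homotopy, the $m$ original branch points avoid a collar near $*$. Fix $k$ points in that collar. Labelling them by $(\tau_1,\dots,\tau_k)\in\{\sigma,\tau\}^k$ gives a section $s_{\tau_1\dots\tau_k}$ of $Y^{[k]}$, whose composite with $\psi$ induces $U_{\tau_1}\cdots U_{\tau_k}$. The alternating sum of the $2^k$ pullbacks along these sections kills any class pulled back along a forgetful map. For large $k$ it therefore kills $H^i(Y^{[k]})$, and so $(U_\tau-U_\sigma)^k=0$ on $H_i(\Hur_m)$.
\end{proof}

\begin{proof}[Proof of (b)]
By (a), inverting $U_\sigma$ inverts every $U_\tau$. So we may take the limit along $U$, and replace $\Hur$ by $\Hur^{\rm all}$.

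Suppose first that $\Sigma$ is a disc. For large $m$ of the right parity, $\Hur_m$ is connected, by the theorem of Clebsch and Hurwitz (see \cite{Klu}). By \cite[Theorem~1.4.2]{LL1}, each of its components has the same rational $H_i$ as $\Conf_m$, via the projection, once $m$ is large in terms of $i$. (For the limit, see also \cite[Corollary~5.4]{RW}.) So the limit is $H_i(B_\infty)$, the homology of the infinite braid group.

In general, cut $\Sigma$ into a disc along $\rho$ arcs that avoid the collar. Filter $\Hur_m^{\rm all}$ by the open sets where at most $p$ branch points lie on the arcs. The locus where exactly $p$ do has codimension $p$ and trivial normal bundle. We get a spectral sequence, compatible with $U$, in which
$$E^1_{p,j}=\bigoplus_\kappa H_j\big(\Hur^{\rm all}_{m-p}(\text{disc},\Theta_\kappa)\big).$$
Here $\kappa$ runs over the ways to distribute $p$ points among the arcs and to extend $\Theta$ to a neighborhood of the arcs, simply branched at these points. The induced cover $\Theta_\kappa$ of the boundary of the disc has sign $(-1)^{m-p}$.

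On an arc with $l$ points, $\kappa$ is a tuple $(g;\tau_1,\dots,\tau_l)\in S_n\times c^l$, recording the transport along one side and the local monodromies. The differential $d^1$ pushes a point off its arc to either side, with opposite signs. In the limit each summand becomes $H_j(B_\infty)$, on which adding a point acts as the identity. Hence the limit of $(E^1,d^1)$ is $H_*(B_\infty)\otimes C(\Q[S_n])^{\otimes\rho}$. Here, for a right $S_n$-module $W$, we set $C_l(W)=W\otimes\Q[c^l]$ and
\begin{multline*}
d(w;\tau_1,\dots,\tau_l)=\sum_{i=1}^l(-1)^i\big[(w;\tau_1,\dots,\widehat{\tau_i},\dots,\tau_l)\\
-(w\tau_i;\tau_i\tau_1\tau_i,\dots,\tau_i\tau_{i-1}\tau_i,\tau_{i+1},\dots,\tau_l)\big].
\end{multline*}
The spectral sequence for $\Conf_m$ has the same form, with $C(\Q[S_n])$ replaced by the complex having $\Q$ in each degree and zero differential. So it suffices to show that the augmentation $H_l(C(W))\to W_{S_n}$ is an isomorphism for all $l$ and $W$.

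Let $\bar c$ be the average of the elements of $c$. Inserting $\bar c$ before $\tau_1$ is a homotopy between the identity and the action of $\bar c$ on $W$. On a nontrivial irreducible $W$, the element $\bar c$ acts by a scalar other than $1$, so $C(W)$ is acyclic. For $W=\Q$, the term $i=1$ of $d$ vanishes. Thus $H_0(C(\Q))=\Q$, and $H_l(C(\Q))=H_{l-1}(C(\Q[c]))$ for $l\ge1$. Induction on $l$ completes the proof.
\end{proof}

\section{An Estimate for a Shuffle Algebra}\label{S:Alg}
Fix $y,t$ as in Theorem~\ref{T:Top}. From now on, implied constants depend only on $n,y,t$. Put $\delta=yt^3\le1/(2n^4)$. Then
\begin{equation}\label{E:delta}
y\le\delta\le r\delta\le\tfrac1{32},\qquad r^2\delta\le\tfrac18,\qquad y^it^m\le\delta^i\quad\text{if }m\le3i.
\end{equation}

Our vector spaces have a \emph{degree} $m\ge0$ and a \emph{homological degree} $j$. They are finite-dimensional in each degree, so all spectral sequences below converge. Graded duals keep the same bidegrees. Put
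$$\|M\|=\sum_{m,j}\dim M_{m,j}\;y^{m-j}t^m.$$
This is multiplicative on tensor products, and raising $j$ by one multiplies it by $y^{-1}$. For a connected graded algebra $B$ with augmentation ideal $B^+$, write $\Tor^B=\Tor^B(\Q,\Q)$, graded by total homological degree. A minimal resolution shows that $\|\Tor^B(\Q,M)\|\le\|\Tor^B\|\,\|M\|$, and likewise for right modules.

\subsection{The algebras}
We work with Yetter--Drinfeld modules, that is, $S_n$-graded spaces with a compatible action of $S_n$. The braiding is $a\otimes b\mapsto\pm(g\cdot b)\otimes a$, where $g$ is the $S_n$-grade of $a$ and $\pm$ is the Koszul sign for the homological degree. Take three letters for each $\tau\in c$:
$$\begin{array}{c|c|c|c}
\text{letter}&(m,j)&S_n\text{-grade}&\text{image under }g\\ \hline
x_\tau&(1,0)&\tau&\sgn(g)\,x_{g\tau g^{-1}}\\
z_\tau&(2,0)&1&z_{g\tau g^{-1}}\\
\xi_\tau&(2,1)&1&\xi_{g\tau g^{-1}}
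\end{array}$$
Their span $\mathfrak a$ is a nonunital dg algebra in this category. The only nonzero products of letters are $x_\tau x_\tau=z_\tau$, and the only nonzero differentials are $d\xi_\tau=z_\tau$.

Let $\tA$ be the quantum quasi-shuffle algebra of $\mathfrak a$ \cite{JRZ}. This is the dg Hopf algebra dual to the tensor algebra on $\mathfrak a^*$, in which $f\in\mathfrak a^*$ has coproduct $f\otimes1+1\otimes f+\mu^*f$, with $\mu$ the product of $\mathfrak a$. Concretely, $\tA$ has a basis of words in the letters, and its coproduct is deconcatenation. The product $u*v$ is the sum over all shuffles, performed with the braiding, in which a letter of $u$ may also be multiplied by the letter of $v$ just after it. For example,
\begin{equation}\label{E:prod}
x_\sigma*x_\tau=x_\sigma|x_\tau-x_{\sigma\tau\sigma}|x_\sigma\quad(\sigma\ne\tau),\qquad x_\tau*x_\tau=z_\tau.
\end{equation}
We need two quotients and two subalgebras of $\tA$.
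\begin{itemize}
\item Killing the words that contain a $z$ or a $\xi$ gives the quantum shuffle algebra $A$ on the letters $x_\tau$. The map $\tA\to A$ is a quasi-isomorphism, by the K\"unneth formula.
\item Killing the words that contain an $x$ or a $z$ gives the ordinary shuffle algebra $\cS$ on the odd letters $\xi_\tau$.
\item The words that do not end in a $\xi$ span a subalgebra $K$.
\item The $x_\tau$ generate a Hopf subalgebra $D$ of $\tA$, contained in $K$.
\end{itemize}
If $u$ is a word in $K$ and $v$ is a word in the $\xi$'s, then $u*v$ is $u|v$ plus words with fewer final $\xi$'s. So $\tA$ is a free left $K$-module, with $1$ in a basis, and $\Q\otimes_K\tA=\cS$. In forming $\Tor^K$ we ignore the differential.

We also use the following standard argument of Milnor and Moore \cite{MM}.

\begin{lemma}\label{L:Free}
Let $B$ be a connected graded Hopf algebra in our category, and let $B'$ be a subalgebra in the category with $\Delta B'\subset B\otimes B'$. Then $B$ is a free left $B'$-module.
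\end{lemma}

\begin{proof}
Lift a homogeneous basis $(\bar b_i)$ of $\bar B=B/B'^+B$ to elements $b_i$. They generate $B$ over $B'$. The map $B\to B\otimes\bar B$ induced by $\Delta$ is left $B'$-linear. It sends $b_i$ to $1\otimes\bar b_i$ plus terms whose second factor has lower degree. Applied to a relation $\sum a_ib_i=0$, it shows that $a_i=0$ for the $b_i$ of largest degree.
\end{proof}

\begin{lemma}\label{L:D}
We have $\|\Tor^D\|\ll1$.
\end{lemma}

\begin{proof}
By \eqref{E:prod}, the quadratic relations of $D$ are the sums $\sum x_\sigma x_\tau$ over the orbits of $(\sigma,\tau)\mapsto(\sigma\tau\sigma,\sigma)$ on pairs with $\sigma\ne\tau$. Let $R$ be the algebra defined by these relations. They are primitive, so $\varphi:R\to D$ is a surjection of Hopf algebras. It is bijective in degrees at most $2$.

The quadratic dual of $R$ has generators $[\tau]$ and relations $[\tau]^2=0$ and $[\sigma][\tau]=[\sigma\tau\sigma][\sigma]$. It is the associated graded of $\Q[S_n]$ for the word length in $c$, and it is Koszul, by a theorem of Visy in the form given by Bianchi \cite[Proposition~7.14]{Bia}. Its Hilbert series is $\prod_{k=1}^{n-1}(1+kx)$. Hence $\Tor^R$ has dimension $n!$, and $R$ has Hilbert series $\prod_{k=1}^{n-1}(1-kx)^{-1}$.

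Let $J=\{a\in R:(1\otimes\varphi)\Delta a=a\otimes1\}$. This is a subalgebra with $\Delta J\subset R\otimes J$, and its graded dual is $R^*/(D^*)^+R^*$. Lemma~\ref{L:Free} for $D^*\subset R^*$ shows that the Hilbert series of $R$ is the product of those of $J$ and $D$. Lemma~\ref{L:Free} for $J\subset R$ then shows that the surjection $\Q\otimes_JR\to D$ is an isomorphism, and that $\Tor^R(D,\Q)=\Tor^J$. Also $J_1=J_2=0$, $J_3=\ker(R_3\to D_3)$, and $\dim J_m\le r^m$.

We need a better bound for $J_3$. View the letters of a word as edges of a graph on $\{1,\dots,n\}$. Both $R$ and $D$ are graded by the vertex sets of the nontrivial components of this graph, together with the degree carried by each component.

A graded piece of $R_3$ with more than one component has the form $x_\tau R'$, where $R'\subset R_2$ is supported away from $\tau$; this is because disjoint letters anticommute. Such a piece injects into $D$, as one sees from the words beginning with $x_\tau$. For $n=2,3,4$ the Hilbert series gives $\dim R_3=1,15,90$. So the pieces with a single component, on $2$, $3$ or $4$ given vertices, have dimensions $1$, $15-3=12$ and $90-6-48-6=30$. Therefore
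$$\dim J_3\le\binom n2+12\binom n3+30\binom n4\le\frac54n^4.$$
By \eqref{E:delta},
$$\beta:=y^{-2}\|J^+\|\le\tfrac54n^4\delta+\sum_{m\ge4}r^m\delta^{m-2}<\tfrac23.$$
The bar complex gives $\|\Tor^J_j\|\le(y\beta)^j$.

Now use the spectral sequence $\Tor^D_p(\Q,\Tor^R_j(D,\Q))\Rightarrow\Tor^R_{p+j}$. Its bottom row is $\Tor^D$. Each class there either survives or maps to a row with $j\ge1$. Hence
$$\|\Tor^D\|\le\|\Tor^R\|+y^{-1}\sum_{j\ge1}(y\beta)^j\,\|\Tor^D\|\le\|\Tor^R\|+\tfrac34\|\Tor^D\|.$$
This also holds with $\Tor^D$ truncated to degrees at most $m$, when its norm is finite. So $\|\Tor^D\|\le4\|\Tor^R\|$.
\end{proof}

\begin{lemma}\label{L:K}
We have $\|\Tor^K\|\ll1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:Free}, $\tA$ is a free left $D$-module, so its summand $K$ is projective. Thus $\Tor^K(\Q\otimes_DK,\Q)=\Tor^D$. Let $L$ be the kernel of $\Q\otimes_DK\to\Q$. The long exact sequence gives
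$$\|\Tor^K\|\le\|\Tor^D\|+y^{-1}\|L\|\,\|\Tor^K\|.$$

The letters $x_\tau$ and $z_\tau$ lie in $D^+$, so $L$ is spanned by the words in $K$ of length $k\ge2$. There are $2r(3r)^{k-1}$ of length $k$. Suppose such a word has $a$ letters $x$, $b$ letters $z$ and $e$ letters $\xi$. It contributes at most $y^it^m$ to $y^{-1}\|L\|$, where
$$i=a+2b+e-1\ge k-1,\qquad m=a+2b+2e.$$
Since $a+b\ge1$ and $k\ge2$, we have $3i-m=2a+4b+e-3\ge0$. By \eqref{E:delta},
$$y^{-1}\|L\|\le\sum_{k\ge2}2r(3r\delta)^{k-1}=\frac{6r^2\delta}{1-3r\delta}\le\frac{24}{29}.$$
We conclude by truncation, as before.
\end{proof}

\subsection{Dividing by the stabilization operators}
Let $u_\tau=[x_\tau^*|x_\tau^*]\in\Ext_A(\Q,\Q)$, in bar notation. It has bidegree $(2,2)$. Let $P$ be the polynomial ring on $r$ variables of this bidegree, also denoted $u_\tau$.

\begin{proposition}\label{P:Alg}
Let $F$ be a complex of graded left $A$-modules, finite-dimensional in each degree. There is a dg $P$-module $\Omega$, free as a graded module and finite-dimensional in each degree, with the following properties. Its homology is the graded dual of $\Tor^A(\Q,F)$, each $u_\tau$ acts on this by the Yoneda product, and
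$$\|H(\Omega/P^+\Omega)\|\ll\|H(F)\|.$$
\end{proposition}

\begin{proof}
View $F$ as a dg $\tA$-module, and let $W=\cS\otimes^{\mathbb L}_{\tA}F$, formed with the bar construction. Filter $F$ by its truncations, and then filter by the number of letters $\xi$, which removes the differential of $\tA$. Since $\cS=\Q\otimes_K\tA$ and $\tA$ is free over $K$, Lemma~\ref{L:K} gives
$$\|H(W)\|\le\|\Tor^K(\Q,H(F))\|\ll\|H(F)\|.$$

The algebra $\cS$ is a connected graded-commutative Hopf algebra over $\Q$, so it is free graded-commutative \cite{MM}. Write $\cS=\Lambda\otimes\cS'$. Here $\Lambda$ is the exterior algebra on the $\xi_\tau$, and $\cS'$ is free on generators of word length $k\ge2$, at most $r^k$ of each length.

Then $\Tor^{\cS'}$ is free graded-commutative on the suspended generators, each of norm $y^{k-1}t^{2k}$. For $k=2$ the suspended generators are odd, so they generate a finite-dimensional algebra. For $k\ge3$ the norm is at most $\delta^{k-1}$, by \eqref{E:delta}. Thus
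$$\|\Tor^{\cS'}\|\le(1+yt^4)^{r^2}\prod_{k\ge3}(1-\delta^{k-1})^{-r^k}\ll1.$$
It follows that the dg $\Lambda$-module $W'=\Lambda\otimes^{\mathbb L}_{\cS}W\simeq\Q\otimes^{\mathbb L}_{\cS'}W$ satisfies $\|H(W')\|\ll\|H(F)\|$.

Because $\tA\to A$ is a quasi-isomorphism,
$$\Q\otimes^{\mathbb L}_\Lambda W'\simeq\Q\otimes^{\mathbb L}_{\tA}F\simeq\Q\otimes^{\mathbb L}_AF.$$
Compute the left side with the Koszul resolution of $\Q$ over $\Lambda$, and dualize. The result is a dg module $\Omega=P\otimes W'^*$ over $P=\Ext_\Lambda(\Q,\Q)$, with $\Omega/P^+\Omega=W'^*$.

The variable of $P$ indexed by $\tau$ acts through the class $[\xi_\tau^*]\in\Ext_{\tA}(\Q,\Q)=\Ext_A(\Q,\Q)$. In the dual of the bar complex of $\tA$ we have $d[z_\tau^*]=\pm[\xi_\tau^*]\pm[x_\tau^*|x_\tau^*]$. So this class is $\pm u_\tau$, and we absorb the sign into the variable.
\end{proof}

\section{Proof of Theorem~\ref{T:Top}}\label{S:Top}
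We treat all choices of $\Theta$ over $\partial_0$ at once. Let $\mathcal X_m$ be the disjoint union of the spaces $\Hur^{\rm all}_m/\Gamma$ over all $g\in S_n$, where $g$ is the monodromy around $\partial_0$ with the sheets numbered at $*$. Let $\mathcal X_m^{\rm full}$ be the part with monodromy group $S_n$. Proposition~\ref{P:Stable} holds for each $g$, and it passes to the quotient by the finite group $\Gamma$.

\subsection{Cells}
Present $\Sigma$ as a rectangle in which $2\rho$ disjoint intervals of the right edge are glued in pairs, forming $\rho$ arcs. The other three edges lie in $\partial_0$. Use the numbering at $*$ to number the sheets along the top edge.

A configuration consists of some points on the arcs and some points in the open rectangle. The latter lie on $j\ge0$ vertical lines, which we call columns. Fixing the number of points on each column and each arc gives an open cell of $\Conf_m$ of dimension $m+j$. We lift these cells to $\mathcal X_m$.

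Let $M$ be the vector space spanned by the lifted cells with no columns, graded by $m$ and placed in homological degree $0$. Over a configuration of $m$ points there are $r^m(n!)^\rho/|\Gamma|$ points of $\mathcal X_m$. Hence
\begin{equation}\label{E:M}
\|M\|=\frac{(n!)^\rho}{|\Gamma|}(1-ryt)^{-\rho}\le\frac{(2\cdot n!)^\rho}{|\Gamma|}.
\end{equation}

Label each point of a column by its monodromy along a loop that descends from the top edge just to the left of the column. Read from bottom to top, the labels form a word in the $x_\tau$. Cut $\Sigma$ along vertical lines between the columns, and just after the last one. Covers of the pieces glue uniquely, by the numbering on the top edge. So a lifted cell amounts to $j$ nonempty words and a basis element of $M$.

In the Borel--Moore cellular chain complex, the boundary of a cell has two kinds of terms. In the first, two adjacent columns merge. This gives the signed sum over shuffles with Hurwitz moves, which is the product in $A$, exactly as in \cite[\S4]{ETW}. In the second, the last column reaches the right edge and its points land on the arcs. This term involves only the last word and the element of $M$, so it defines a map $A^+\otimes M\to M$. The identity $\partial^2=0$ says that this map makes $M$ an $A$-module.

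With suitable orientations, the cellular complex is therefore the bar complex $B(\Q,A,M)=\bigoplus_j(A^+)^{\otimes j}\otimes M$. By Poincar\'e duality, $H_i(\mathcal X_m)$ is dual to its homology in bidegree $(m,m-i)$. Adding a branch point with monodromy $\tau$ at the far left prepends the column $x_\tau^*$ to a cochain. So $U_\tau$ acts as $u_\tau$, up to a sign independent of $\tau$.

\subsection{The monodromy condition}
For a subgroup $G\le S_n$, let $A_G\subset A$ be spanned by the words with all letters in $G$. Let $M_G\subset M$ be spanned by the covers with monodromy contained in $G$.

The words that do not end in a letter from $G$ form a basis of $A$ as a right $A_G$-module. Indeed, if $u$ is such a word and $v$ is a word in $A_G$, then $u*v$ is $u|v$ plus words with a shorter final string of letters from $G$. Hence the subcomplex
$$F_G=A\otimes_{A_G}B(A_G,A_G,M_G)\subset B(A,A,M)$$
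has homology $A\otimes_{A_G}M_G$, of norm at most $\|A\|\,\|M\|\le2\|M\|$.

Let $F^G=F_G/\sum_{G'\subsetneq G}F_{G'}$. It is free over $A$ on the cells with monodromy group exactly $G$. The complex $F_G$ has a filtration with quotients $F^{G'}$, one for each $G'\le G$. By induction on $|G|$, we get $\|H(F^G)\|\ll\|M\|$.

Put $F=F^{S_n}$. Then $\Q\otimes_AF$ is the cellular complex of $\bigsqcup_m\mathcal X^{\rm full}_m$. Proposition~\ref{P:Alg} gives a dg $P$-module $\Omega$ with
$$H(\Omega)=\bigoplus_{m,i}H_i(\mathcal X_m^{\rm full}),\qquad \|H(\Omega/P^+\Omega)\|\ll\|M\|.$$
A class in $H_i(\mathcal X^{\rm full}_m)$ has norm $y^it^m$.

\subsection{Restoring the operators}
Fix $\sigma\in c$. Put $p_1=u_\sigma$, and let $p_2,\dots,p_r$ be the differences $u_\tau-u_\sigma$ with $\tau\ne\sigma$. Let $\Omega_k=\Omega/(p_1,\dots,p_k)\Omega$. There are exact sequences
$$0\to\Omega_{k-1}\xrightarrow{\,p_k\,}\Omega_{k-1}\to\Omega_k\to0.$$

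Let $I_k$ be the kernel of $p_k$ on $H(\Omega_{k-1})$, and let $I_k^\infty$ be the subspace killed by some power of $p_k$. The long exact sequence gives $\|I_k\|\le(yt^2)^{-1}\|H(\Omega_k)\|$. Multiplication by $p_k$ raises $m$ by $2$ and preserves $i=m-j$. So, indexing by $(m,i)$,
$$\dim(I_k^\infty)_{m,i}\le\sum_{e\ge0}\dim(I_k)_{m+2e,i}.$$
Since $t>1$, we obtain
\begin{equation}\label{E:desc}
\|I_k^\infty\|\le(1-t^{-2})^{-1}\|I_k\|\ll\|H(\Omega_k)\|.
\end{equation}

For $k\ge2$, the operator $p_k$ is locally nilpotent on $H(\Omega)$, by Proposition~\ref{P:Stable}(a). By the long exact sequences, it is then locally nilpotent on every $H(\Omega_l)$. Thus $I_k^\infty=H(\Omega_{k-1})$ for $k\ge2$. Applying \eqref{E:desc} for $k=r,r-1,\dots,1$ gives $\|I_1^\infty\|\ll\|M\|$.

Finally, by Proposition~\ref{P:Stable}(b), every class in $\widetilde H_i(m)$ is killed by a power of $U_\sigma$, and so lies in $I_1^\infty$. Together with \eqref{E:M}, this proves Theorem~\ref{T:Top}.\qed

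\section{Further Directions}
Take $t\ge2$ and $y=1/(2n^4t^3)$. Every constant in the proof of Theorem~\ref{T:Top} is then $O_n(t^b)$ for some $b=b(n)$. Letting $t\to\infty$ shows that $\widetilde H_i(m)=0$ for $m>3i+b$, for every $\Sigma$ and $\Theta$. The power $q^{-1/6}$ in $\theta$ reflects this slope of $1/3$. It cannot be improved in Theorem~\ref{T:Count} for $n=3$, because of the secondary term of size $q^{5N/6}$ found in \cite{Kur,Ah1}.

We have no reason to think that the bound $4n^8$ is optimal. It comes from the $O(n^4)$ classes of homological degree one that appear in Lemmas~\ref{L:D} and~\ref{L:K}, each of which is weighted by $q^{-1/2}$. It would be interesting to lower this bound. Reaching every $q$ of characteristic $>n$, as Wood's conjecture predicts, seems to require cancellation among the Frobenius eigenvalues rather than a bound on their number.

\end{document}
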